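# An expansive homeomorphism of the Menger curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Menger universal curve admits an expansive homeomorphism. This answers the question whether any one-dimensional locally connected continuum admits one. The examples are explicit invariant sets of a hyperbolic automorphism of the 4-torus. They are topologically mixing, have dense periodic points, and fall into continuum many conjugacy classes.

## 1. Introduction

A homeomorphism $f$ of a compact metric space is *expansive* if there is $\eta>0$ such that $\sup_{n\in\mathbb Z}d(f^nx,f^ny)>\eta$ whenever $x\ne y$. A *Peano continuum* is a compact, connected, locally connected metric space. A *Peano curve* is a Peano continuum of topological dimension one.

**Problem.** Does some Peano curve admit an expansive homeomorphism? In particular, does the Menger curve?

### Previous results

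Mañé [Ma] proved that a compact metric space with an expansive homeomorphism is finite-dimensional. Tori give locally connected examples in every dimension $n\ge2$. Solenoids [W] are one-dimensional examples, but they are not locally connected. Hancock [Ha] and Przytycki [P] constructed invariant sets of Anosov diffeomorphisms with prescribed dimension.

The results on Peano curves have been negative. There is no expansive homeomorphism of:

- a Peano continuum with a free arc (Kawamura [Kw]);
- a one-dimensional compact ANR (Kato [K1]);
- a nondegenerate Peano continuum in the plane (Kato [K2]; see also Aarts and Oversteegen [AO] for the Sierpiński curve).

Kawamura, Tuncali and Tymchatyn [KTT] proved that a Peano curve with an expansive homeomorphism must be nowhere planar and nowhere rim-countable, and must have finitely many cyclic elements. Rodriguez Hertz [RH] extended the last two conclusions to the wider class of continuum-wise expansive homeomorphisms. She records the Problem as open, and notes that no example was known even in that wider class. I know of no later solution.

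### New results

Write $\mathbb T^4=(\mathbb R^2/\mathbb Z^2)^2$. For an integer $N\ge12$ let
$$F(y,z)=(z,\,Nz-y).$$
This automorphism of $\mathbb T^4$ is hyperbolic. It is therefore expansive, and so is its restriction to any compact invariant set.

**Theorem A.** *There is a compact set $X\subset\mathbb T^4$ with $F(X)=X$ such that $X$ is homeomorphic to the Menger curve and $F|_X$ is topologically mixing with dense periodic points. In particular, the Menger curve admits an expansive homeomorphism.*

**Theorem B.** *The Menger curve admits $2^{\aleph_0}$ pairwise non-conjugate mixing expansive homeomorphisms. Every two-sided subshift on a finite alphabet embeds in a mixing expansive homeomorphism of the Menger curve.*

Section 7 also shows that no Anosov diffeomorphism in dimension less than four has an invariant Peano curve.

### The method

The construction has parallels with two ideas of Carvalho and Darji [CD].

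The first is that splicing a past to a future can be possible for points and impossible for continua. They use this to show that transitive Anosov diffeomorphisms lose the shadowing property on the hyperspace of continua [CD, Theorems 2.5 and 2.10]. A similar failure occurs here, with the local product of hyperbolic dynamics in place of shadowing in the Hausdorff metric. In our set, every past can be spliced to a whole continuum of futures, and vice versa. This leads to local connectedness. But between any nondegenerate continuum of pasts and any nondegenerate continuum of futures, some splice is forbidden. A uniform form of this prohibition gives dimension one.

The second idea is to obtain a continuum with a prescribed itinerary by thickening, pulling back and intersecting, with a tree ensuring connectedness [CD, Theorem 3.6]. The proof of Lemma 5 resembles this scheme, with a cycle missing at most one vertex in place of the tree.

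The coding in Section 2 is the standard coding by homoclinic points, which goes back to Vershik; see [S].

### Classical facts used

- **(T1)** A continuum is locally connected if, for every $\varepsilon>0$, it is a finite union of subcontinua of diameter less than $\varepsilon$ (Sierpiński; see [N, Chapter VIII]).
- **(T2)** A nondegenerate Peano continuum containing no simple triod is an arc or a simple closed curve [N, Chapter VIII]. The plane contains no uncountable family of pairwise disjoint simple triods (Moore [Mo]).
- **(T3)** A compact metric space has dimension at most one if, for every $\varepsilon>0$, it has a continuous map to a finite graph with fibres of diameter less than $\varepsilon$. A finite union of compact sets of dimension at most one has dimension at most one [E, Chapter 1].
- **(T4)** A Peano curve with no local cut point and no nonempty open subset embeddable in the plane is homeomorphic to the Menger curve (Anderson [A, Theorem XII]). Here $z$ is a *local cut point* if $V\setminus\{z\}$ is disconnected for some connected open $V\ni z$.

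## 2. Coding

Fix $N\ge12$ and put $M=N+3$. The reader may take $N=12$ and $M=15$. Let $\lambda>1$ satisfy $\lambda+\lambda^{-1}=N$, so that $N-1<\lambda<N$. Let $A=\{0,1,\dots,M\}$ and $\mathbb N=\{0,1,\dots\}$.

For a finite or bounded one-sided sequence of numbers or vectors, put
$$\operatorname{val}(a)=\sum_{l\ge0}a_l\lambda^{-l}.$$
Let $L=M\lambda/(\lambda-1)$. Then $1<L/\lambda<2$, and the intervals $t+\lambda^{-1}[0,L]$, $t\in A$, have union $[0,L]$. Iterating gives
$$\operatorname{val}(A^{\mathbb N})=[0,L].\tag{1}$$

For a bounded two-sided sequence $a$, the equation
$$Nx_n-x_{n-1}-x_{n+1}=a_n\qquad(n\in\mathbb Z)\tag{2}$$
has the bounded solution
$$x_n(a)=(\lambda-\lambda^{-1})^{-1}\sum_{l\in\mathbb Z} a_l\lambda^{-|n-l|}.$$
Every bounded solution satisfies $\|x\|_\infty\le\|a\|_\infty/(N-2)$, so the bounded solution is unique. Summing (2) against powers of $\lambda^{-1}$ gives
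$$\sum_{l\ge0}a_{n+l}\lambda^{-l}=\lambda x_n-x_{n-1},\qquad
\sum_{l\ge0}a_{n-1-l}\lambda^{-l}=\lambda x_{n-1}-x_n.\tag{3}$$

Given two sequences $a,b$ with entries in $A$, call an index $n$ **tame** if either $6\le a_n\le N-3$, or both $a_n$ and $b_n$ lie in $\{0,M\}$. In particular, $n$ is tame if $a_n\in\{6,7,8,9\}$.

**Lemma 1.** *Let $a,b\in A^{\mathbb Z}$, and suppose $c=x(a)-x(b)$ is integer-valued. Then $|c_n|\le1$ for all $n$, and $c_n=0$ for every tame $n$.*

*Proof.* We have $\|c\|_\infty\le M/(N-2)<2$. If $c_n\ne0$, then (2) gives $N-2\le|a_n-b_n|\le N+2$. At a tame index, $|a_n-b_n|$ is either at most $N-3$ or equal to $N+3$. ∎

**Lemma 2.** *Let $a,b\in A^{\mathbb N}$ with $\operatorname{val}(a)=\operatorname{val}(b)$.*

1. *If $n$ is tame, then $|a_n-b_n|\le2$.*
2. *If $n-1,n,n+1$ are tame, then $a_n=b_n$.*
3. *If $n-1,n$ are tame, then $\operatorname{val}(a_0\dots a_{n-1})=\operatorname{val}(b_0\dots b_{n-1})$.*

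*Proof.* Extend both sequences by zeros to the left, and let $c=x(a)-x(b)$. By (3), $c_{-1}=c_0=0$. By (2), $c$ is integer-valued, so Lemma 1 applies. Parts 1 and 2 follow from (2). In part 3, formula (3) shows that the tails starting at $n$ have equal values. Hence so do the initial words. ∎

Our alphabet is the set of lattice points on the boundary of a square:
$$D=\{d=(d^1,d^2)\in A^2:\ d^1\in\{0,M\}\text{ or }d^2\in\{0,M\}\}.$$
Superscripts $1,2$ denote coordinates, and $e_1,e_2$ are the unit vectors. Two letters are *adjacent* if they differ by $\pm e_1$ or $\pm e_2$. This makes $D$ a cycle. We write $0$ for the letter $(0,0)$.

For $a\in D^{\mathbb Z}$ define
$$\pi(a)=(x_{-1}(a),x_0(a))\bmod\mathbb Z^4 .$$
The map $\pi$ is continuous. By (2), $\pi\sigma=F\pi$, where $\sigma$ is the left shift, and
$$\pi(a)=\pi(b)\iff x_n(a)-x_n(b)\in\mathbb Z^2\text{ for all }n.\tag{4}$$

The *future* of $a$ is $a^+=(a_0,a_1,\dots)$ and its *past* is $a^-=(a_{-1},a_{-2},\dots)$. Put
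$$\Phi(a)=(\operatorname{val}(a^-),\operatorname{val}(a^+))\in\mathbb R^2\times\mathbb R^2 .$$
By (3), $\pi=\rho\circ\Phi$, where $\rho:\mathbb R^4\to\mathbb T^4$ is a linear isomorphism followed by the quotient map. Thus $\rho$ has countable fibres and is injective on every set of sufficiently small diameter.

## 3. The invariant set

For $i\in\{1,2\}$ and $\alpha,\beta\in\{0,1\}$, let $\langle i,\alpha,\beta\rangle$ be the letter $d$ with
$$d^i=8+\alpha,\qquad d^{3-i}=M\beta .$$
These eight distinct letters are **special**. All other letters are **free**. The bit $\beta$ selects one of two opposite sides of the square, and $\alpha$ selects a position on that side.

Let $k\ge2$. A sequence $a_0a_1\dots$ of letters has a **$k$-gate of type $(\alpha,\beta)$** if, for some $i\in\{1,2\}$,
$$a_k^i=6,\qquad a_l^i=7\quad(k<l<2k),\qquad a_{2k}=\langle i,\alpha,\beta\rangle .$$
This depends only on $a_0\dots a_{2k}$.

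Fix an infinite set $\Lambda\subset\{2,3,\dots\}$.

**Definition.** For $k\in\Lambda$, a word $a_{-2k-1}\dots a_{2k}$ is **forbidden of rank $k$** if, for some $\alpha,\beta\in\{0,1\}$,

- $a_0a_1\dots a_{2k}$ has a $k$-gate of type $(\alpha,\beta)$, and
- $a_{-1}a_{-2}\dots a_{-2k-1}$ has a $k$-gate of type $(\beta,\alpha)$.

The two gates may use different values of $i$. A finite or infinite word is **admissible** if no block of consecutive letters in it is forbidden.

Let $\Sigma\subset D^{\mathbb Z}$ be the subshift of admissible sequences, and put
$$Y=\Phi(\Sigma),\qquad X=\pi(\Sigma)=\rho(Y).$$
Then $X$ is compact and $F(X)=X$.

The reverse of a forbidden word is forbidden. So the reversal $(a_l)\mapsto(a_{-1-l})$ preserves $\Sigma$, and it exchanges the two components of $\Phi$. Since forbidden words begin and end with special letters, we also have:

**(F)** *An admissible word remains admissible when finitely or infinitely many free letters are added at either end.*

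**Lemma 3.** *If $p$ is an admissible left-infinite word, then $pd$ is admissible for all but at most one letter $d$.*

*Proof.* Suppose $pd$ is not admissible. Then it ends with a forbidden word, of rank $k$ say, and $d=\langle i,\alpha,\beta\rangle$. We recover $d$ from $p$.

The last letter of $p$ has $i$-th coordinate $7$, and its other coordinate is $0$ or $M$. This determines $i$. The $i$-th coordinates of $p$ end with a $6$ followed by exactly $k-1$ sevens. This determines $k$. The forbidden word has length $4k+2$, so its first letter is a determined letter of $p$. That letter has the form $\langle j,\beta,\alpha\rangle$, which determines $\alpha$ and $\beta$. ∎

**Lemma 4.** *The system $(X,F)$ is topologically mixing and has dense periodic points.*

*Proof.* Let $v,w$ be nonempty admissible finite words, and let $m\ge4|w|$. Suppose a forbidden word of rank $k$ occurs in $v0^mw$. It cannot lie in $v$, and its last letter is nonzero, so it ends in $w$. Its last $k+1$ letters are nonzero, so $k+1\le|w|$. Its length $4k+2$ is therefore less than $m$. Since its first letter is nonzero, it lies inside $w$, a contradiction.

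Thus $v0^mw$ is admissible for all large $m$, and by (F) it extends to a point of $\Sigma$. The same argument shows that the periodic sequence with repeating block $w0^m$ is admissible. So $\Sigma$ is mixing and has dense periodic points. Both properties pass to the factor $X$. ∎

## 4. $X$ is a Peano continuum

For an admissible left-infinite word $p$, let
$$K(p)=\{\operatorname{val}(a):\ a\in D^{\mathbb N},\ pa\text{ is admissible}\}\subset\mathbb R^2 .$$
This set is compact. By (F), it contains the value of every sequence of free letters.

**Lemma 5.** *Each $K(p)$ is a Peano continuum containing a simple triod.*

*Proof.* **Connectedness.** Let $Q=[0,L]^2$ and
$$K_n(p)=\bigcup\{\operatorname{val}(w)+\lambda^{-n}Q:\ |w|=n,\ pw\text{ is admissible}\}.$$
Since $d+\lambda^{-1}Q\subset Q$ for $d\in D$, these compact sets decrease with $n$. They contain $K(p)$, and each square in the union contains the point $\operatorname{val}(w)$ of $K(p)$. Hence $K(p)=\bigcap_nK_n(p)$.

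We prove by induction on $n$ that $K_n(p)$ is connected for every $p$. We have $K_0(p)=Q$ and
$$K_{n+1}(p)=\bigcup_{d:\ pd\text{ admissible}}\bigl(d+\lambda^{-1}K_n(pd)\bigr).$$
By Lemma 3, the letters in this union form the cycle $D$ with at most one vertex deleted, which is a connected graph. It suffices to show that the pieces belonging to adjacent letters $d$ and $d+e_i$ meet.

The points
$$Ne_i=\operatorname{val}(Ne_i,0,0,\dots),\qquad \lambda^{-1}e_i=\operatorname{val}(0,e_i,0,0,\dots)$$
are values of free sequences. So they belong to $K(q)$ for every admissible $q$. Since $N=\lambda+\lambda^{-1}$,
$$d+\lambda^{-1}(Ne_i)=(d+e_i)+\lambda^{-1}(\lambda^{-1}e_i).\tag{5}$$
This is the required common point. Thus $K(p)$ is a decreasing intersection of continua, hence a continuum.

**Local connectedness.** For each $n$, the set $K(p)$ is the union of the finitely many continua $\operatorname{val}(w)+\lambda^{-n}K(pw)$, where $|w|=n$ and $pw$ is admissible. Apply (T1).

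**A triod.** Let $q=p0$. Every letter may follow $q$, because the penultimate letter of a forbidden word is nonzero. So $K(q)$ is the union of the continua
$$P_d=d+\lambda^{-1}K(qd)\subset d+[0,2]^2\qquad(d\in D).$$
By (5), the sets $B_-=\bigcup_{d^1\le7}P_d$ and $B_+=\bigcup_{d^1\ge7}P_d$ are continua.

A point of $B_-\cap B_+$ has first coordinate in $[7,9]$. It therefore lies in some $P_d$ with $5\le d^1\le9$, and its second coordinate lies in $[0,2]\cup[M,M+2]$. Both intervals occur, since $B_-\cap B_+$ contains $P_{(7,0)}$ and $P_{(7,M)}$. Thus $B_-\cap B_+$ is disconnected, and $K(q)$ is not an arc.

Now $\lambda^{-1}K(q)$ is a nondegenerate subcontinuum of $K(p)$. It is proper, because it omits $Ne_1$. Every nondegenerate proper subcontinuum of an arc or a simple closed curve is an arc. So $K(p)$ is neither of these, and (T2) gives a simple triod. ∎

Let $w=w_{-n}\dots w_{n-1}$ be an admissible word, with $n\ge0$. Let $[w]$ be the set of sequences in $\Sigma$ that agree with $w$ on these indices, and put $R(w)=\Phi([w])$. In the maximum norm, $\operatorname{diam}R(w)\le L\lambda^{-n}$. We call $\pi([w])=\rho(R(w))$ a **tile of level $n$**.

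Let $U(w)$ be the set of values of sequences consisting of $w_0\dots w_{n-1}$ followed by free letters. Define $S(w)$ in the same way from $w_{-1}\dots w_{-n}$. Both sets are uncountable, since $\operatorname{val}$ is injective on $\{0,e_1\}^{\mathbb N}$. By (F),
$$S(w)\times U(w)\subset R(w).$$

**Lemma 6.** *The set $R(w)$ is a nondegenerate continuum with no cut point, and it does not embed in the plane.*

*Proof.* Let $a\in[w]$, and put $s=\operatorname{val}(a^-)$ and $p=(a_l)_{l<n}$. The sequences of $\Sigma$ that agree with $a$ at all indices $l<n$ have $\Phi$-image
$$\{s\}\times\bigl(\operatorname{val}(w_0\dots w_{n-1})+\lambda^{-n}K(p)\bigr).\tag{6}$$
This is a continuum containing $\{s\}\times U(w)$. Each nonempty slice $R(w)\cap(\{s\}\times\mathbb R^2)$ is a union of such sets. It is therefore connected and contains $\{s\}\times U(w)$. By reversal, each nonempty slice $R(w)\cap(\mathbb R^2\times\{u\})$ is connected and contains $S(w)\times\{u\}$.

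Let $z=(s_0,u_0)\in\mathbb R^4$. Choose $s_*\in S(w)\setminus\{s_0\}$ and $u_*\in U(w)\setminus\{u_0\}$. The union $C$ of the two slices through $(s_*,u_*)$ is connected and misses $z$.

Take any $(s,u)\in R(w)\setminus\{z\}$. If $s\ne s_0$, the slice with first component $s$ misses $z$ and meets $C$ at $(s,u_*)$. Otherwise $u\ne u_0$, and the slice with second component $u$ misses $z$ and meets $C$ at $(s_*,u)$. Hence $R(w)\setminus\{z\}$ is connected for every $z$. Taking $z\notin R(w)$ shows that $R(w)$ itself is connected.

Finally, for each of the uncountably many $s\in S(w)$, the slice over $s$ contains a set of the form (6), and hence a simple triod. These triods are pairwise disjoint. By (T2), $R(w)$ does not embed in the plane. ∎

The case $n=0$ shows that $X$ is a nondegenerate continuum. For each $n$, the finitely many tiles of level $n$ cover $X$, and their diameters tend to zero as $n\to\infty$. By (T1), **$X$ is a Peano continuum**. For all large $n$, every $R(w)$ of level $n$ is mapped homeomorphically by $\rho$ onto its tile.

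## 5. $X$ has dimension one

Let $K=\operatorname{val}(D^{\mathbb N})\subset[0,L]^2$, so that $Y\subset K\times K$. We will map $K$ to a graph $G$ with small fibres, in such a way that the image of $Y$ misses an interior point of every square of $G\times G$.

Fix $k\in\Lambda$. Let $\Xi$ be the finite set of numbers $\operatorname{val}(t_0\dots t_{2k-1})$, where
$$t_0,\dots,t_{k-2}\in A,\qquad t_{k-1}=7,\qquad t_k=6,\qquad t_l=7\quad(k<l<2k).\tag{7}$$
Let $\theta=\sum_{l\ge1}7\lambda^{-l}=7/(\lambda-1)\in(0,1)$. For $\xi\in\Xi$ and $\alpha\in\{0,1\}$, put
$$I_\xi=\xi+\lambda^{-2k}[8,10],\qquad m_{\xi,\alpha}=\xi+\lambda^{-2k}(8+\alpha+\theta).$$

**Lemma 7.** *The intervals $I_\xi$ are pairwise disjoint subsets of $[0,L]$. If $b\in A^{\mathbb N}$ and $\operatorname{val}(b)\in I_\xi$, then*
$$b_k=6,\qquad b_l=7\quad(k<l<2k),\qquad 6\le b_{2k}\le11 .$$
*If moreover $\operatorname{val}(b)=m_{\xi,\alpha}$, then $b_{2k}=8+\alpha$.*

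*Proof.* Choose a word (7) with value $\xi$. By (1) and $L/\lambda>1$, every $y\in I_\xi$ is the value of an extension $t\in A^{\mathbb N}$ of this word with $t_{2k}\in\{8,9\}$. In particular $I_\xi\subset[0,L]$.

Suppose $\operatorname{val}(b)=y$. The indices $k-1,\dots,2k$ are tame for the pair $t,b$. Lemma 2 gives $b_l=t_l$ for $k\le l<2k$, and $|b_{2k}-t_{2k}|\le2$. It also gives $\xi=\operatorname{val}(b_0\dots b_{2k-1})$. Hence $y$ lies in only one of the intervals.

If $y=m_{\xi,\alpha}$, we may take $t_{2k}=8+\alpha$ and $t_l=7$ for $l>2k$. Then $2k+1$ is tame as well, so $b_{2k}=t_{2k}$. ∎

**Proposition 8.** $\dim X=1$.

*Proof.* **Step 1: collapsing the gaps.** Let $I=\bigcup_\xi I_\xi$ and $r=|\Xi|$. Let $\psi:[0,L]\to[0,r]$ be the continuous nondecreasing function that maps the $j$-th interval $I_\xi$ from the left affinely onto $[j-1,j]$, and is constant on each component of $[0,L]\setminus I$. It takes integer values outside $I$.

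Put $\delta=L\lambda^{1-k}$. Given $y=\operatorname{val}(b)\in[0,L]$, define $\xi$ by taking $t_l=b_l$ for $l\le k-2$ in (7). Then both $y$ and $I_\xi$ lie in $\operatorname{val}(b_0\dots b_{k-2})+[0,\delta]$. Applying this to midpoints, every closed subinterval of $[0,L]$ of length $2\delta$ contains some $I_\xi$. So $\psi$ increases by at least $1$ on it. Consequently
$$|\psi(y)-\psi(y')|\le2\ \Longrightarrow\ |y-y'|<6\delta.\tag{8}$$

**Step 2: the side of a point.** Suppose $y\in K$ and $y^i\in I$. Let $a\in D^{\mathbb N}$ be any sequence with value $y$. By Lemma 7, $6\le a_{2k}^i\le11$. Since $a_{2k}\in D$, it follows that $a_{2k}^{3-i}=M\beta$ for some $\beta\in\{0,1\}$. Lemma 7, applied to the other coordinate, now shows that $y^{3-i}\notin I$.

The bit $\beta$ depends only on $y$. Indeed, for two choices of $a$, the index $2k$ is tame for their $(3-i)$-th coordinate sequences. By Lemma 2 these entries differ by at most $2$, so they are equal.

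Therefore the four compact sets
$$K^{i,\beta}=\operatorname{val}\{a\in D^{\mathbb N}:\ \operatorname{val}(a)^i\in I,\ a_{2k}^{3-i}=M\beta\}$$
are pairwise disjoint, and their union is $\{y\in K: y^1\in I\text{ or }y^2\in I\}$.

**Step 3: a map to a graph.** Define $h:K\to\mathbb R$ by
$$h(y)=(-1)^\beta\operatorname{dist}(\psi(y^i),\mathbb Z)\quad\text{on }K^{i,\beta},$$
and by $h=0$ on the closed set where $\psi(y^1)$ and $\psi(y^2)$ are both integers. These five closed sets cover $K$, and the definitions agree on overlaps. So $h$ is continuous, and so is
$$\varphi(y)=(\psi(y^1),\psi(y^2),h(y))\in\mathbb R^2\times\mathbb R .$$

By Step 2, the image of $\varphi$ lies in the finite graph $G$ with edges
$$E(v,i,\beta)=\{(v+\tau e_i,\ (-1)^\beta\min(\tau,1-\tau)):\ 0\le\tau\le1\},$$
where $v,v+e_i\in\{0,\dots,r\}^2$ and $\beta\in\{0,1\}$. This is a square grid with every edge doubled. Call $\beta$ the *side* of the edge. For an edge $E$ and $\alpha\in\{0,1\}$, let $E_\alpha$ be its interior point with parameter $\tau=(\alpha+\theta)/2$.

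If $E=E(v,i,\beta)$ and $\varphi(y)=E_\alpha$, then $y\in K^{i,\beta}$ and $y^i=m_{\xi,\alpha}$ for some $\xi$. Lemma 7 and Step 2 give:

**(∗)** *If $E$ has side $\beta$, $a\in D^{\mathbb N}$, and $\varphi(\operatorname{val}(a))=E_\alpha$, then $a$ has a $k$-gate of type $(\alpha,\beta)$.*

**Step 4: every square is punctured.** Let $E,E'$ be any edges, with sides $\beta,\beta'$. We claim that
$$(E_{\beta'},E'_{\beta})\notin(\varphi\times\varphi)(Y).$$
Otherwise this point is the image of $\Phi(a)$ for some $a\in\Sigma$. By (∗), $a^-$ has a $k$-gate of type $(\beta',\beta)$, and $a^+$ has a $k$-gate of type $(\beta,\beta')$. Then $a_{-2k-1}\dots a_{2k}$ is forbidden, a contradiction.

**Step 5: retraction.** The space $G\times G$ is a finite union of squares $E\times E'$ that meet only along their boundaries. In each square, project radially from the missing interior point onto the boundary. These projections fix the boundaries, so they combine into one continuous map. Composing with $\varphi\times\varphi$ gives a continuous map $g$ from $Y$ to the 1-skeleton of $G\times G$, which is a finite graph.

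Radial projection keeps a point in its square. It therefore changes each of the four $\psi$-coordinates by at most $1$. If $g(z)=g(z')$, the $\psi$-coordinates of $z$ and $z'$ thus differ by at most $2$. By (8),
$$\|z-z'\|_\infty<6L\lambda^{1-k}.$$

Since $\Lambda$ is infinite, $k$ can be taken arbitrarily large. By (T3), $\dim Y\le1$. The space $X$ is a finite union of tiles homeomorphic to compact subsets of $Y$, so $\dim X\le1$. Equality holds because $X$ is a nondegenerate continuum. ∎

## 6. $X$ is the Menger curve

**Lemma 9.** *If two tiles of the same level meet, their intersection is uncountable.*

*Proof.* Let the level be $n$, and let $a\in[v]$ and $b\in[w]$ satisfy $\pi(a)=\pi(b)$. By (4) and Lemma 1, $c=x(a)-x(b)$ takes values in $\{-1,0,1\}^2$. Put $c'_l=c_l$ for $l\le n$ and $c'_l=0$ for $l>n$. Let
$$\Delta_l=Nc'_l-c'_{l-1}-c'_{l+1}.$$
Then $\Delta_l=a_l-b_l$ for $l<n$, and $\Delta_l=0$ for $l\ge n+2$. The coordinates of $\Delta_n=Nc_n-c_{n-1}$ and $\Delta_{n+1}=-c_n$ have absolute values in $\{0,1,N-1,N,N+1\}$.

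Any vector $\Delta$ with such coordinates is a difference $d-\tilde d$ of two free letters. To see this, choose $d^1\in\{0,M\}$ so that $\tilde d^1=d^1-\Delta^1$ lies in $A$. Choose $\tilde d^2\in\{0,M\}$ so that $d^2=\tilde d^2+\Delta^2$ lies in $A$. Then $d,\tilde d\in D$. All their coordinates lie in $\{0,\dots,4\}\cup\{N-1,\dots,N+3\}$, so both letters are free.

Choose free letters with $d_l-\tilde d_l=\Delta_l$ for $l=n,n+1$. For any one-sided sequence $t$ of free letters, set
$$a'=(a_l)_{l<n}\,d_n\,d_{n+1}\,t,\qquad b'=(b_l)_{l<n}\,\tilde d_n\,\tilde d_{n+1}\,t .$$
By (F), $a'\in[v]$ and $b'\in[w]$. Since $a'_l-b'_l=\Delta_l$ for all $l$, uniqueness of the bounded solution of (2) gives $x(a')-x(b')=c'$. By (4), $\pi(a')=\pi(b')$.

As $t$ varies, $\Phi(a')$ takes uncountably many values. Since $\rho$ has countable fibres, so does $\pi(a')$. ∎

**Proof of Theorem A.** By Section 4 and Proposition 8, $X$ is a Peano curve. Every nonempty open subset of $X$ contains tiles of arbitrarily high level. By Lemma 6, it does not embed in the plane.

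Let $V\subset X$ be connected and open, and let $z\in V$. Let $W$ be the union of the tiles of level $n$ that contain $z$. The other tiles of that level form a finite family of closed sets missing $z$, so $W$ is a neighbourhood of $z$.

For large $n$ we have $W\subset V$, and by Lemma 6 each tile in this union remains connected after $z$ is removed. By Lemma 9, any two of these tiles share a point other than $z$. Hence $W\setminus\{z\}$ is connected.

Suppose $V\setminus\{z\}$ is the disjoint union of nonempty open sets $V_1,V_2$. Then $W\setminus\{z\}$ lies in one of them, say $V_1$. So $V_1\cup\{z\}$ and $V_2$ are open and disconnect $V$, a contradiction. Thus $X$ has no local cut point.

By (T4), $X$ is homeomorphic to the Menger curve. Lemma 4 gives the dynamical assertions. ∎

## 7. Further consequences

**Proof of Theorem B.** Call $a\in D^{\mathbb Z}$ *rigid* if each of its letters has the form $(t,0)$ with $6\le t\le N-3$.

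A rigid sequence is the only preimage of its image under $\pi$. Indeed, suppose $\pi(b)=\pi(a)$ with $b\in D^{\mathbb Z}$. Every index is tame in the first coordinate, so Lemma 1 and (2) give $b^1=a^1$. Then $b^2_n\in\{0,M\}$ for all $n$. So every index is also tame in the second coordinate, and $b=a$.

The rigid sequences that avoid $t=8,9$ consist of free letters. They form a full shift on $N-10$ symbols inside $\Sigma$, and $\pi$ embeds it in $X$. Since $N$ can be arbitrarily large, every subshift embeds in one of our systems.

Now fix $N$, and write $X_\Lambda$ for the set constructed from $\Lambda$. For $k\ge2$, let $a^{(k)}$ have the letter $(6,0)$ at indices $k$ and $-k-1$, the letter $(8,0)$ at indices $2k$ and $-2k-1$, and $(7,0)$ elsewhere. This sequence is rigid and has just two special letters. Its past and future both have $k$-gates of type $(0,0)$. Hence
$$\pi(a^{(k)})\in X_\Lambda\iff k\notin\Lambda .$$
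So the $2^{\aleph_0}$ infinite sets $\Lambda$ give pairwise distinct sets $X_\Lambda$.

Let $\eta$ be an expansive constant for $F$. Two distinct continuous maps $X_\Lambda\to\mathbb T^4$ that commute with $F$ are at uniform distance greater than $\eta$. The space $C(X_\Lambda,\mathbb T^4)$ is separable, so there are only countably many such maps. Thus each $X_\Lambda$ is conjugate to only countably many $X_{\Lambda'}$, and there are $2^{\aleph_0}$ conjugacy classes. ∎

Finally, known results show that the ambient dimension in Theorem A is the least possible.

**Proposition 10.** *Let $f$ be an Anosov diffeomorphism of a closed connected manifold of dimension two or three. The only nondegenerate Peano continuum $Z$ with $f(Z)=Z$ is the whole manifold.*

*Proof.* Replacing $f$ by $f^{-1}$ if necessary, the unstable bundle is one-dimensional. Such an Anosov diffeomorphism is conjugate to a hyperbolic toral automorphism (Franks [F], Newhouse [Ne]), so assume $f$ is one.

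The unstable line is dense in the torus. Otherwise the quotient by its closure would be a nontrivial torus with an automorphism whose eigenvalues all have modulus less than one, which is impossible. So the linear flow in the unstable direction is minimal.

An expansive homeomorphism of a nondegenerate Peano continuum has a nondegenerate continuum in every local unstable set (Hiraide [Hi]; see also [RH]). Hence $Z$ contains an unstable segment. Its forward images are arbitrarily long unstable segments, and by minimality their union is dense. So $Z$ is the whole torus. ∎
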